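\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\J}{\mathsf J}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title{Cutoff for the Thorp shuffle on every even number of cards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
\noindent
We show that the Thorp shuffle on $n$ cards has cutoff at time $2\log_2 n$
as $n\to\infty$ through all even integers. This matches the lower bound given
by counting coin flips. For general $n$ the best published upper bound is
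$O(\log^4 n)$. The proof rests on a fourth moment estimate for systems of
paths, and does not use the hypercube structure that is present when $n$ is a
power of two.
\end{abstract}

\section{Introduction}
When does a deck that is being shuffled become random? The answer is known
to first order for random transpositions \cite{DS} and for the riffle shuffle
\cite{BD}. It is also known for random-to-random insertions, where a series of
upper bounds (see Morris and Qin \cite{MQ}) ended in the theorem of Bernstein
and Nestoridi \cite{BN}. In each of these cases the sharp bound came from an
exact formula for the eigenvalues or the transition probabilities. Here we find
the answer for a classical shuffle with no known formula of either kind.

Let $Q^t$ be the law of the permutation produced by $t$ steps of a shuffle of
$n$ cards. The {\it mixing time} is
\[
T^{(n)}_{\rm mix}(\eps)=\min\Big\{t:\ \tfrac12\sum_{\sigma\in S_n}
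|Q^t(\sigma)-1/n!|\le\eps\Big\},
\]
and the shuffle has {\it cutoff} if the first order asymptotics of this time
are the same for all $\eps\in(0,1)$.

In the shuffle introduced by Thorp \cite{Th} in 1973, the number of cards is
even and the deck is cut exactly in half. The bottom cards of the two piles are
dropped in an order decided by a fair coin, then the next two, and so on.
A step uses $n/2$ coins, so about $2\log_2 n$ steps are needed before most
permutations can occur at all.

For $n=2^d$, Morris \cite{M1} proved an upper bound of $O(d^{44})$. The
exponent was lowered to $29$ by Montenegro and Tetali \cite{MT}, to $3$ by
Morris \cite{M3} and to $5/3$ by Jiang \cite{Ji}. Preprints of OpenAI
\cite{O1,O2} obtain the correct order $d$, with constants $1600$ and $512$, and
leave cutoff open. All of these arguments identify the deck with a hypercube.
For general even $n$ the best published bound is $O(\log^4n)$, due to Morris
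\cite{M2}. We show that the counting bound is asymptotically exact for all even
$n$. Thus the shuffle turns $(1+o(1))\log_2 n!$ coin flips into an almost
uniform permutation. We do not determine the size of the cutoff window.

When $n$ is a power of two, a single card is exactly uniform after $d$ steps,
and a few consecutive steps form a union of smaller Thorp shuffles. Both facts
fail in general. Sections \ref{low} and \ref{local} supply substitutes for them.

Several ideas come from earlier work. We use the Fourier method of \cite{DS}
and the multiplicity argument of Sarnak and Xue \cite{SX} and Gowers \cite{Go}.
Routing along alternating cycles goes back to Bene\v s \cite{Be}. For $n=2^d$,
the preprints \cite{O6} use such cycles to bound small moments of densities.
They also use encodings that omit forced bits, cancellation for isolated cards,
and signed tensors in the sense of Berele and Regev \cite{BR}. Lemma \ref{cs} is
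a network version of the inequality of Carlen, Lieb and Loss \cite{CLL}, and
Section \ref{particles} was suggested by the product test of Harrow and
Montanaro \cite{HM}. The main new points are the sharp moment bounds in Lemmas
\ref{cycles}(a) and \ref{fourth}, and the strict gains in Lemmas \ref{colorgain}
and \ref{partgain}.

\section{Main result}
Logarithms are to base $2$, the number $n$ is even, and $d=\lfloor\log n\rfloor$.
From now on $Q$ is one step of the Thorp shuffle.

\begin{theorem}\label{main}
For every $\eps>0$ there is a $c>0$ such that, for all large even $n$,
\[
n!\sum_{\sigma\in S_n}Q^t(\sigma)^2\le 1+n^{-c}\qquad\mbox{whenever }t\ge(2+\eps)\log n .
\]
Consequently $T^{(n)}_{\rm mix}(\eps)=(2+o(1))\log n$ for every $\eps\in(0,1)$.
\end{theorem}

We regard $Q$ as an element of the group algebra $\C[S_n]$, with products
written in chronological order. For a partition $\lambda$, let $D=D_\lambda$ be
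the dimension of the corresponding irreducible unitary representation, and let
$X(\lambda)$ be the image of $X\in\C[S_n]$. The {\it level} of $\lambda$ is
$j=n-\lambda_1$. Standard facts about representations can be found in \cite{FH}.

We write $\|X\|$ for the operator norm and $\|X\|_r=(\Tr|X|^r)^{1/r}$ for
$r=2,4$. These three norms are multiplicative under tensor products. They can
only increase if the entries of a matrix are replaced by upper bounds for their
absolute values. Also $\|XY\|_2\le\|X\|_4\|Y\|_4$.

Fix $\eps\in(0,\frac12]$ and put $T=\lceil(1+\eps)d\rceil$. The theorem follows
from two lemmas.

\begin{lemma}\label{lowlemma}
For every $\omega>0$ there is a $c>0$ such that, for large $n$,
\[
D\,\|Q^{2T}(\lambda)\|_2^2\le n^{-cj}\qquad\mbox{whenever }1\le j\le n^{1-\omega}.
\]
\end{lemma}

\begin{lemma}\label{highlemma}
There are $\omega\in(0,\frac12)$ and $c>0$ such that, for large $n$,
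\[
D\,\|Q^{T}(\lambda)\|_4^4\le D^{-c}\qquad\mbox{whenever }\log D\ge n^{1-\omega}.
\]
\end{lemma}

They are proved in Sections \ref{low} and \ref{high}, using tools from Section
\ref{paths}.

\begin{proof}[Proof of Theorem \ref{main}]
Up to a fixed permutation, $Q$ is the average over a Young subgroup
$(S_2)^{n/2}$. By Young's rule $Q(\lambda)=0$ if $\lambda$ has more than $n/2$
rows, and we ignore such $\lambda$ from now on. For the others,
\begin{equation}\label{dim}
\log D\le n/20\quad\mbox{implies}\quad j\le\log D\ \mbox{ and }\ D\ge(n/2j)^j .
\end{equation}
To see this, let $L$ be the length of the longest row or column. If $L\le n/8$
the hook formula gives $D\ge(4/e)^n$. Otherwise keep that line and
$i=\min(n-L,\lfloor L/2\rfloor)$ other boxes. Tableaux with $1,\dots,i$ in the
line show that $D\ge\binom Li\ge(L/i)^i$, and (\ref{dim}) follows.

There are at most $2^j$ partitions of level $j$, and $2^{O(\sqrt n)}$ in all.
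So Plancherel's formula and the two lemmas give
\[
n!\sum_\sigma Q^{2T}(\sigma)^2-1=\sum_{\lambda\ne(n)}D\|Q^{2T}(\lambda)\|_2^2
\le\sum_{j\ge1}(2n^{-c})^j+2^{O(\sqrt n)-cn^{1-\omega}} .
\]
The left side does not increase with time and $\eps$ is arbitrary. This proves
the first claim, and the upper bound on the mixing time follows by
Cauchy--Schwarz. If $t\le2\log n-3$, the support of $Q^t$ has at most
$2^{tn/2}=o(n!)$ elements. This gives the lower bound.
\end{proof}

\section{Systems of paths}\label{paths}
Number the positions by $\Z_n$. A step consists of $n/2$ {\it switches}. Switch
$y$ connects its inputs $y,y+n/2$ to its outputs $2y,2y+1$ according to a fair
coin. The transition matrix $p$ of one card is doubly stochastic, and
\begin{equation}\label{one}
p^u(x,y)=2^{-u}\,\#\{0\le r<2^u: 2^ux+r\equiv y\},\qquad |p^u(x,y)-1/n|\le2^{-u}.
\end{equation}
In particular a path of at most $d$ steps is determined by its two ends.

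A {\it system} of length $u$ consists of $k$ labelled paths of $u$ steps. Each
path comes with an interval of steps, possibly empty, during which it is
{\it active}. Two paths {\it meet} at a step if they use the same switch, and
this defines the {\it meeting graph} on the labels. If both are active when they
meet, they {\it collide} if they use different inputs and different outputs, and
otherwise they {\it conflict}. The weight $w$ of the system is $0$ if there is a
conflict, and otherwise
\[
w=2^{-uk+\#\{\text{collisions}\}} .
\]
For given intervals and starts, $w$ is the probability of the paths when active
cards use a common array of coins, each inactive card uses a private array, and
runs with a conflict are discarded. The same is true backwards in time. If all
paths are always active, summing $w$ over systems from $a$ to $b$ gives the
matrix of $Q^u$ on the set $\Omega_k$ of $k$-tuples of distinct positions.

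To {\it rewire} a system at a collision is to exchange the continuations of the
two paths, together with the right ends of their intervals. This preserves the
weight, the starts and the components of the meeting graph.

\subsection{Cycles}
Put $v=\min(u,d)$. Consider two systems of positive weight with the same starts.
Their collisions at step $i$ form two matchings $G_i$ and $G_i'$ of the cards.
Let $\cyc$ be the total number of cycles in the graphs $G_i\cup G_i'$ for
$i\le v$. A double edge counts as a cycle.

\begin{lemma}\label{cycles}
Fix the first system. Choose the second uniformly from the systems obtained from
a given one by rewiring at steps $i\le v$. Then
\begin{enumerate}
\item[(a)] $\E\,2^{\cyc}\le2^{\delta vk}$ for every $\delta>0$ and $v\ge v_0(\delta)$;
\item[(b)] $\E\,2^{\cyc/4}\le2^{O(k\log^2v)}$ for $v\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We look only at the first $v$ steps. The second system is given by one fair bit
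for each of its $B$ collisions. By Kraft's inequality it suffices to describe it
by a prefix-free code of length $B-\cyc+\delta vk$ in (a), and
$B-\cyc/4+O(k\log^2v)$ in (b). Since paths are determined by their ends,
different rewirings permute the ends differently. So $L$ paths have at most
$\log L!$ collisions with each other. In particular two paths have at most one.

To {\it expose} a cycle of length $L$ at step $i$ through a known card $x$, write
down $i$, $L$ and the place in the cycle of one card $z$. Then walk round the
cycle from $x$, in both directions, until $z$ is reached. (If $z=x$, go once
round, starting with the $G_i$-edge.) A $G_i$-edge leads to a card whose label is
known, and we trace its second path forward to step $i$. A $G_i'$-edge leads to a
known input of a switch, and we trace the path backward to learn its label. While
tracing, we write the bit of each collision that is not yet known. At the end we
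know the label of $z$ and its position before step $i$, so we know its path up to
there without writing anything. Suppose that $B'$ bits become known, and that
they all lie on the paths of $L'$ of the cards. The best choice of $z$ then saves
at least $(B'-L\log L)/L'$ bits, at an extra cost of $O(\log(vL))$ bits. The code
is a sequence of exposures followed by the bits that remain unknown.

(b) At most $k$ cycles are longer than $v$. Use rounds $L=2,4,8,\ldots<2v$. In
round $L$, for each card in turn, expose its last cycle with length in $(L/2,L]$,
if it has one. Every other cycle with length in this range has more than $L/4$
edges in its $G'_i$, and all their bits are known by the end of round $L$. Each
bit that became known by then has saved $1/L$ or more. The errors total
$O(k\log^2v)$, which proves (b).

(a) Fix $L_0$ large and $\kappa$ small. At most $kv/L_0$ cycles are longer than
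$L_0$. Make each card a {\it pilot} independently with probability $\kappa$, and
call a cycle {\it good} if at least half of its cards are pilots.

There is an $N_0=N_0(L_0,\kappa)$ such that, among any $N_0$ cycles of the same
length $L\le L_0$ through a card, one is good with probability at least
$1-\kappa$. Indeed, two cards are adjacent in at most two cycles, so a set of
cards carries boundedly many cycles. By the sunflower lemma \cite{ER} we can find
$h$ of the cycles whose sets of cards have all pairwise intersections equal to
one kernel, with $h$ as large as we like. If $h>L^2$, then in one of these cycles
no two cards of the kernel are adjacent, so the kernel has at most $L/2$ cards.
The $h$ petals are disjoint, so with probability at least $1-(1-\kappa^L)^h$ one
of them consists of pilots.

Call a cycle of length $L\le L_0$ {\it exceptional} if one of its cards lies in
no later good cycle of length $L$. Apply the last paragraph to the last $N_0$
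cycles of each length through each card. It shows that the pilots can be chosen
so that
\[
v\cdot\#\{\text{pilots}\}+\#\{\text{exceptional cycles}\}\le2\kappa kv+kL_0N_0 .
\]
Write down the set of pilots and the bits on their paths. Then use rounds
$L=2,4,6,\ldots\le L_0$, exposing in round $L$ the last good cycle of length $L$
through each card. We can take $L'=L/2$, so each bit that becomes known in round
$L$ saves $2/L$. A cycle of length $L$ that is not exceptional has $L/2$ bits,
all known by the end of round $L$. Unless one of them lies on a pilot's path,
together they save at least one bit. So the code has length at most
$B-\cyc+kv(1/L_0+2\kappa)+O_{L_0,\kappa}(k\log v)$.
\end{proof}

\subsection{The fourth moment}
\begin{lemma}\label{fourth}
Let $\delta>0$, $v\ge v_0(\delta)$ and $u\le2v$. Let $Z\ge0$ be a function of
systems that is invariant under rewiring. For $a,b\in\Z_n^k$, let $M(a,b)$ be the
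sum of $wZ$ over systems from $a$ to $b$, and let $z(a)$ be the sum of $wZ^2$
over systems from $a$. Then
\begin{equation}\label{f1}
\|M\|_4^4\le2^{\delta vk}\,2^{-vk}\sum_az(a)^2 .
\end{equation}
If $Z$ is also invariant under permuting the labels, then
\begin{equation}\label{f2}
\|M\|_4^2\le2^{\delta vk}\,2^{-vk}\sum_az(a) .
\end{equation}
\end{lemma}

\begin{proof}
Consider pairs of systems with a common start and given ends $b,b'$. Choose their
intervals and generate them backwards. For the steps after $v$ the weights are
subprobabilities. For $i\le v$ let $x_i,x_i'$ be the two positions of a card.
Then $x_i'\equiv x_i+e_i$, where $e_0=0$ and
$e_i=2e_{i-1}+(x_i'\bmod2)-(x_i\bmod2)$. Since $|e_i|<2^i$, there are at most two
possibilities for $e_v$. Given $x_i,x_i',e_i$ we know $e_{i-1}$, so a single
binary choice selects the card's inputs at step $i$ in both systems. The
matchings $G_i,G_i'$ are known before these choices are made, and each edge ties
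two choices together. So there are at most $2^{c_i}$ options, where
\[
c_i=k-|G_i|-|G_i'|+\#\{\text{cycles at step }i\}
\]
is the number of components of $G_i\cup G_i'$. Let $r$ be $2^{-\sum c_i}$ times
the weights of the steps after $v$. Then
\begin{equation}\label{route}
ww'=2^{-vk}\,2^{\cyc}\,r,\qquad\mbox{and}\qquad\sum r\le(2u^4)^k\ \mbox{ for fixed }b,b'.
\end{equation}
For a set $\cS$ of starts, let $M_\cS$ consist of the corresponding rows of $M$.
Let $r_\cS$ be the maximum over $b,b'$ of $\sum r$, summed over pairs starting in
$\cS$. By Cauchy--Schwarz and Lemma \ref{cycles}(a),
\[
\|M_\cS\|_4^4=\sum_{b,b'}\Big(\sum ww'ZZ'\Big)^2
\le r_\cS2^{-vk}\sum ww'2^{\cyc}Z^2Z'^2
\le r_\cS2^{\delta vk/2-vk}\sum_{a\in\cS}z(a)^2 .
\]
Taking $\cS=\Z_n^k$ gives (\ref{f1}).

For (\ref{f2}), let $\cS$ range over the orbits of $S_k$ on $\Z_n^k$. Then
$\|M\|_4^2\le\sum_\cS\|M_\cS\|_4^2$, and $z$ is constant on each orbit. So it
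suffices to show that $r_\cS\le u^{O(k)}2^{-vk}|\cS|$. Let $f$ be the empirical
distribution of a tuple in $\cS$, and define
\[
h_i(x)=2^{-i}\sum_{y\in\Z_n}f(y)\sum_{l\in\Z:\ l\equiv x-2^iy}e^{-|l|/(v2^i)} .
\]
Then $h_0\ge f$ and $h_v=O(v2^{-v})$. Moving $x$ by at most $2^i$ changes
$h_i(x)$ by a factor of at most $e^{1/v}$. Also
$h_i(2y)=\frac12(h_{i-1}(y)+h_{i-1}(y+n/2))$.

Two cards joined by an edge at step $i$ use the two inputs of one switch in one
of the systems. Since $|e_i|<2^i$, the AM--GM inequality shows that their product
of $h_{i-1}(x_{i-1})$ is at most $e^{4/v}$ times their product of $h_i(x_i)$.
Each component has a matching that covers all but at most one card, and for that
card we average over the two options. So each backward step multiplies the mean
of $\prod h_i(x_i)$ by at most $e^{2k/v}$. Hence
$\sum r\prod_xf(a_x)\le u^{O(k)}2^{-vk}$. Finally
$\prod_xf(a_x)\ge e^{-k}/|\cS|$ for $a\in\cS$.
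\end{proof}

\subsection{A product inequality}
\begin{lemma}\label{cs}
Run cards from fixed distinct positions through any network of independent fair
switches. Take disjoint groups of cards, and let $F_i\ge0$ be a function of the
paths of the $i$th group. Let $[F_i]^2$ be the mean of $F_i^2$ when the cards
move independently. Let $\iota$ be the number of collisions within groups. Then
\[
\E\Big(2^{-\iota/2}\prod_iF_i\Big)\le\prod_i[F_i].
\]
If the groups are single cards, and $Z$ is the conditional mean of $\prod F_i$
given the paths of some other cards, then $\E Z^2\le\prod_i[F_i]^2$.
\end{lemma}

\begin{proof}
Finner's inequality \cite{Fi} says that $\E\prod f_i\le\prod(\E f_i^2)^{1/2}$ for
nonnegative functions of independent variables, provided that each variable
affects at most two of the functions. Let $h_{i,u}$ be the mean of $F_i^2$ when
the cards of group $i$ are continued independently after time $u$. A coin affects
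at most two cards. A collision within group $i$ at most doubles the conditional
mean of $h_{i,u}$. So $\prod_ih_{i,u}^{1/2}$, discounted by $2^{-1/2}$ for each
such collision, is a supermartingale. This proves the first claim.

For the second, $Z^2$ is the conditional mean of the product over two copies of
the network. The copies share the coins met by the conditioning cards, and their
other coins are independent. Each coin still affects at most two factors.
\end{proof}

\section{Proof of Lemma \ref{lowlemma}}\label{low}
Put $\gamma=j/n\le n^{-\omega}$. In this section $\lesssim$ denotes inequality up
to a factor $n^{o(j)}$. Let $\bar\lambda$ be $\lambda$ without its first row. The
functions on $\Omega_j$ contain $D_{\bar\lambda}$ copies of $\lambda$, those on
$\Omega_{j-1}$ contain none, and $D\le(e/\gamma)^jD_{\bar\lambda}$. Extend
functions and matrices from $\Omega_j$ to $\Z_n^j$ by zero. Let $\J$ be the
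$n\times n$ matrix with all entries $1/n$. Then $\Pi=(1-\J)^{\otimes j}$ fixes
the copies of $\lambda$, and it suffices to prove that
\begin{equation}\label{lowgoal}
\|\Pi Q^T\Pi Q^T\Pi\|_2^2\lesssim\gamma^jn^{-cj}.
\end{equation}

We often use the following count. Start $i\le j$ cards, with given intervals, at
independent uniform positions, and run them for $T$ steps. Then
\begin{equation}\label{forest}
\Pr(\mbox{the meeting graph has at most $q$ components})\lesssim\gamma^{i-q}.
\end{equation}
Indeed, there are at most $2^ij^{i-q}$ rooted forests with $i-q$ edges. Given all
the coins, a card meets the path of its parent with probability at most $2T/n$.

\subsection{First and last meetings}
For each card apply to $w$, as a function of that card's interval, the formal
identity
\[
[1,T]=\emptyset+\sum_{\sigma\le\tau}
\big([\sigma,\tau]-[\sigma+1,\tau]-[\sigma,\tau-1]+[\sigma+1,\tau-1]\big).
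\]
This writes $Q^T$ as a sum of $n^{o(j)}$ terms. In each term a card $x$ is either
{\it idle} or has an interval $[\sigma_x,\tau_x]$, and the paths have a weight
$w^\circ$ that is a signed sum of at most $4^j$ weights. This weight does not
depend on the paths outside their intervals. It vanishes unless
\begin{equation}\label{event}
\mbox{each card $x$ that is not idle meets such a card at step $\sigma_x$, and one at step $\tau_x$.}
\end{equation}
Fix a term for each of the two factors $Q^T$ in (\ref{lowgoal}). Outside its
intervals a card moves by matrices $p^l(1-\J)$. By (\ref{one}) such a matrix is
bounded entrywise by $n2^{-l}\J$, and also by $\min(1,n2^{-l})\,p^l(1+\J)$. Use
the first bound for stretches that contain a whole idle half, and the second
bound for all other stretches.

A card that is idle in both halves contributes a factor $(n2^{-2T})^2\le\gamma/n$
to the left side of (\ref{lowgoal}). Suppose that $i$ cards are not idle in the
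first half, and let $F$ be the set of those among them that are idle in the
second. Let $M$ be the matrix on these $i$ cards obtained by summing $|w^\circ|$,
and let $\J_F$ apply $\J$ to each card of $F$. Put $G=\prod_xg_x$, where
\[
g_x=\min(1,n2^{1-\sigma_x})\cdot
\begin{cases}\min(1,n2^{\tau_x-T}),&x\notin F,\\ n2^{\tau_x-2T},&x\in F.\end{cases}
\]
We will show that
\begin{equation}\label{half}
G^2\,\|M\J_F\|_4^2\lesssim\gamma^{(i+|F|)/2}\,n^{-ci}.
\end{equation}
The same proof gives the time-reversed bound for the second half. Since
$\|XY\|_2\le\|X\|_4\|Y\|_4$, the two bounds together supply a factor
$\gamma n^{-c}$ for every card that is not idle in both halves, and so prove
(\ref{lowgoal}).

Call a component of the meeting graph {\it big} if it has at least $4/\eps$
cards. Specify which cards lie in big components, in at most $2^i$ ways. The
corresponding part of $M$ is bounded entrywise by a tensor product of a matrix on
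these cards and a matrix on the others. So it suffices to prove (\ref{half}) when
all components are big, and when all are small.

\subsection{Big components}
Apply (\ref{f2}) to the indicator that all components are big. By (\ref{forest}),
$\|M\|_4^2\lesssim\gamma^{(1-\eps/4)i}$. A card of $F$ has $g_x^2=O(n^{-2\eps})$,
so it contributes $O(\gamma n^{-\eps})$. Any other card contributes at most
$\gamma^{3/4}\le\gamma^{1/2}n^{-\omega/4}$. This gives (\ref{half}).

\subsection{Small components}
Two paths collide at most twice in $T$ steps, so there are $O(j/\eps)$
collisions. We may therefore take $M$ to be the kernel of independent paths,
restricted to the event (\ref{event}). We give two bounds.

First, by (\ref{one}), $\|M\J_F\|_2^2$ is at most $2^i$ times the probability
that (\ref{event}) holds in each of two replicas. The first replica has uniform
starts. The second has the same starts, and its paths are resampled, subject to
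having the same ends for $x\notin F$. By (\ref{forest}) the first replica succeeds
with probability $\lesssim\gamma^{i/2}$. In the second, let each $x\in F$ point
to a card that it meets at step $\tau_x$. Deleting one pointer from each cycle
leaves a forest with at least $|F|/2$ edges. Given its start, $x$ uses a given
switch at step $\tau_x$ with probability $O(2^{T-\tau_x}/n)$. The factor
$2^{T-\tau_x}$ is absorbed by $g_x^2$, and so
\begin{equation}\label{sm1}
G^2\|M\J_F\|_2^2\lesssim\gamma^{(i+|F|)/2}\,n^{-2\eps|F|}.
\end{equation}

Second, drop $\J_F$, so that every card has the same ends in both replicas. Count
spanning forests of the union of the two meeting graphs, as in (\ref{forest}).
Components with three or more cards contribute $\gamma^{2/3}$ or less per card.
In a component $\{x,y\}$ the two cards meet at steps $\sigma_x$ and $\tau_x$ in
both replicas. One meeting contributes $\gamma$, and there is a further factor
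$O(n^{-\eps/2})$ in each of the following cases.
\begin{enumerate}
\item If $\sigma_x>T-\eps d/2$ or $\tau_x<\eps d/2$, it comes from $g_x$.
\item If $\sigma_x$ or $\tau_x$ lies in $[\eps d/2,T-\eps d/2]$, it comes from the
second replica. By (\ref{one}), a path with given ends uses a given switch at
such a step with probability $O(n^{-\eps/2})$.
\item Otherwise $\tau_x-\sigma_x>d$, and the second meeting in the first replica
has conditional probability $O(1/n)$.
\end{enumerate}
Hence, with $c'=\min(\omega/6,\eps/4)$,
\begin{equation}\label{sm2}
G^2\|M\J_F\|_2^2\le G^2\|M\|_2^2\lesssim\gamma^{i/2}n^{-c'i}.
\end{equation}
The geometric mean of (\ref{sm1}) and (\ref{sm2}) with weights $1-\eps$ and
$\eps$ gives (\ref{half}). \qed

\section{Proof of Lemma \ref{highlemma}}\label{high}
Throughout, $\log D\ge n^{1-\omega}$ with $\omega<\frac12$, and
$\xi=\max(1,\log(n/\log D))$. Thus $\xi\le\omega\log n$ for large $n$.

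\subsection{Colors and particles}
With a large integer $s\le d$, called a {\it scale}, associate
$m=2^{\lfloor s/4\rfloor}$ and $\ell=\lfloor m^{1/4}\rfloor$. Divide
$\{0,\dots,n-1\}$ into consecutive {\it packets} of length $m$, the last one
possibly shorter. Let $R$ be the group that preserves each packet. Let
$P_{s,L}\in\C[R]$ be the central projection onto the irreducibles of $R$ of
dimension at most $L$.

Let $\cC=\C^\ell\oplus\C^\ell$ be the space of {\it colors}, the first summand
even and the second odd. The group $S_r$ permutes the factors of
$\cC^{\otimes r}$, with a sign whenever two odd factors cross. This commutes with
$Z^{\otimes r}$ for block diagonal $Z$. All matrices on $\cC$ below are block
diagonal. A {\it type} is a pair $(\alpha,\beta)$ of partitions, each with at most
$\ell$ parts, of total size $r$. Its {\it volume} is
\[
\Delta=\prod_i(r/\alpha_i)^{\alpha_i}\prod_i(r/\beta_i)^{\beta_i}.
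\]
By Schur--Weyl duality, $\cC^{\otimes r}$ is the orthogonal sum over types of
$\pi\otimes\Ind(\alpha\otimes\beta')$. Here $\beta'$ is the transpose of $\beta$,
and $\pi$ is the irreducible of $GL_\ell\times GL_\ell$ with highest weight
$(\alpha,\beta)$. Write $\Pi$ for the projection onto a summand. Both the number
of types and $q=\dim\pi$ are at most $(r+1)^{2\ell^2}$. Every constituent $\mu$ of
$\Ind(\alpha\otimes\beta')$ satisfies
\begin{equation}\label{hook}
\Delta\,(r+2)^{-O(\ell^2)}\le D_\mu\le\Delta .
\end{equation}
For the lower bound, $\mu$ contains the union of the diagrams $\alpha$ and
$\beta'$, which has at least $r-\ell^2$ boxes. The product of the hook lengths of
this union is at most
$(r+1)^{\ell^2}\prod_i(\alpha_i+\ell)!\,(\beta_i+\ell)!$, and we may assume
$r\ge\ell$.

Now let $\alpha$ be the first $\ell$ rows of $\lambda$, let $\beta$ list the first
$\ell$ columns of what remains, and let $\nu$ be the rest. Put $k=|\nu|$. From now
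on $\Delta$ and $\Pi$ without subscripts refer to this type. Let $\cH$ be the
representation of $S_n$ induced from $\cC^{\otimes(n-k)}$. It describes $k$
labelled {\it particles}, with a color at every other position. Let $1_S$ be the
projection onto states whose particles occupy the set $S$. By the
Littlewood--Richardson rule $\lambda$ occurs in
$\Ind(\alpha\otimes\beta'\otimes\nu)$. So there are at least $D_\nu$ copies of
$\lambda$ in $\Pi\cH$, and also in the subspace $\cH_0$ of weight
$(\alpha,\beta)$. Moreover
\begin{equation}\label{split}
D\le\binom nk\Delta D_\nu,\qquad \max(\Delta,D_\nu)\ge(\ell/2e)^k .
\end{equation}
For the second inequality, if $\nu$ has a row or column longer than $k/\ell$, then
$\alpha_\ell$ or $\beta_\ell$ exceeds $k/\ell$, so $\Delta\ge\ell^k$. Otherwise
all hooks of $\nu$ are at most $2k/\ell$.

We have $D_\nu\le D$, and (\ref{hook}) gives $\Delta\le D^2$. So
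$k=O(\log D)/s$. Most of our losses are bounded powers of
$\Theta=\binom nk2^km^{\ell^2n/m}$, which satisfies
\begin{equation}\label{theta}
\log\Theta=O\Big(\frac{\xi+\log s}{s}+2^{\xi-s/10}\Big)\log D .
\end{equation}

A {\it product state} off $S$ is a tensor $\phi=\bigotimes_{x\notin S}\phi_x$ of
unit vectors, each of them even or odd. We write $\la\phi|$ for contraction of the
colors against $\phi$.

\begin{lemma}\label{product}
For each of our three norms and any operator $X$ into $\cH$, the norm of
$P_{s,L}X$ is at most $L\Theta^{O(1)}$ times the largest norm of $\la\phi|1_SX$,
over all $S$ and product states $\phi$.
\end{lemma}

\begin{proof}
Let $R_S$ be the pointwise stabilizer of $S$ in $R$, and let $P_S$ project onto
its irreducibles of dimension at most $L$. Since $R_S$ commutes with $1_S$, we
have $P_{s,L}1_S=P_{s,L}P_S1_S$. Assign a type to the colors in each packet. By
(\ref{hook}), $P_S\le\sum\bigotimes_i\Pi_i$, summed over the assignments with
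$\prod\Delta_i\le L\Theta^{O(1)}$.

Let $\Pi_i^0$ project onto the weight space of the $i$th type. This space is
spanned by at most $\Delta_i$ orthonormal product states and contains the highest
weight vectors of that type. By Schur's lemma
$\Pi_i\le q_i\int U^{\otimes}\Pi_i^0(U^*)^{\otimes}\,dU$, the integral being over
$U(\ell)\times U(\ell)$. So $P_S\le\Omega$, where $\Omega$ is a mixture of
projections onto product states with total mass at most $L\Theta^{O(1)}$. Since
$\Omega$ commutes with $R_S$, the norm of $P_S1_SX$ is at most that of
$\Omega1_SX$. Now sum over $S$.
\end{proof}

\begin{lemma}\label{extract}
Let $\mathcal L$ be a linear map from operators on $\bigotimes_i\cC^{\otimes r_i}$
to a normed space. Let $\tau_i,\tau_i'$ be positive semidefinite matrices on $\cC$
of trace at most $1$. Suppose that
$\|\mathcal L(\bigotimes_iZ_i^{\otimes r_i})\|\le1$ whenever
$\Tr(\tau_iZ_i\tau_i'Z_i^*)\le1$ for all $i$. Then for any types,
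\[
\Big\|\mathcal L\Big(\bigotimes_i\Pi_i\Big)\Big\|\le\prod_iq_i^3\Delta_i^{-1/2}.
\]
\end{lemma}

\begin{proof}
We can treat one factor at a time, so we drop the subscript. By approximation we
may assume that $\tau,\tau'$ are invertible. Let $Y$ be diagonal with entries
$\sqrt{\alpha_i/r}$ and $\sqrt{\beta_i/r}$, and let $h$ be a unit highest weight
vector. Then $\pi(Y)h=\Delta^{-1/2}h$. For unitary $U,U'$ the hypothesis applies
to $Z=\tau^{-1/2}UYU'\tau'^{-1/2}$. For unit vectors $e,e'$, integrate
$Z^{\otimes r}$ against the conjugate of $q^2\la e,\pi(U)h\ra\la h,\pi(U')e'\ra$.
By Schur orthogonality the result is
\[
\Delta^{-1/2}\,\pi(\tau)^{-1/2}\,|e\ra\la e'|\,\pi(\tau')^{-1/2}
\]
on the range of $\Pi$, and zero elsewhere. Its image under $\mathcal L$ has norm
at most $q^2$. To obtain $\Delta^{-1/2}\Pi$, replace $|e\ra\la e'|$ by
$\pi(\tau)^{1/2}\pi(\tau')^{1/2}$. This has trace norm at most $q/\Delta$, because
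the eigenvalues of $\tau$ sum to at most $1$, and so $\|\pi(\tau)\|\le1/\Delta$.
\end{proof}

\subsection{Mixing within packets}\label{local}
Put $\Phi(s,L)=\|(Q^s(1-P_{s,L}))(\lambda)\|$.

\begin{lemma}\label{packet}
For all $\eps',\theta\in(0,1)$ there is an $\omega>0$ such that
$\Phi(\lfloor\eps'd\rfloor,D^\theta)\le D^{-\theta/200}$ for large $n$.
\end{lemma}

The proof starts at a small scale and passes to larger ones. The points
$2^ux\bmod n$ are the multiples of $\gcd(2^u,n)$, each taken equally often, and
$m$ is a power of two. It follows that if $m\le2^u\le n$, then
\begin{equation}\label{reach}
\mbox{at most $2^u+m$ inputs of $Q^u$ can reach a given packet, and one can reach all of it.}
\end{equation}

\begin{lemma}\label{three}
The following hold for large $s\le d$.
\begin{enumerate}
\item[(a)] $\Phi(s,L)\le2^{2s+3}L^{-2^{-8s}}$.
\item[(b)] For every $\theta>0$ there is a $\theta'>0$ such that
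$\Phi(s,2^{\theta sj})\le2^{-\theta'sj}$ for $s\ge s(\theta)$, where $j$ is the
level.
\item[(c)] For every $\theta\in(0,1)$ there is a $C(\theta)$ such that, if $n$ is
large and $C(\theta)(\xi+\log^2s)\le s'\le s/2$, then
\[
\Phi(s,D^\theta)\le D^{-\theta/100}+\Phi(s',D^{\theta/100})^{\lfloor s/2s'\rfloor}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Name each position at each time by the final position to which it leads under
one fixed setting of the coins. Up to a fixed permutation on the left, $Q^s$ is
then a product of projections $(1+\tau)/2$, with one transposition $\tau$ for each
switch. The {\it cone} of a packet is the set of switches from which it can be
reached. By (\ref{reach}), the transpositions of a cone generate the symmetric
group of a set of at most $2^{s+1}$ points that contains the packet. The packets
can be divided into $2^{2s+3}$ classes, in each of which these sets are disjoint.

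Let $Y_i$ be the product of the projections in the $i$th cone. Suppose that a unit
vector $f$ is orthogonal to the invariants of the cone's group, and that
$\|Y_if\|^2=1-\eta^2$. Each layer of $Y_i$ moves the vector by at most $\eta$, so
each transposition of the cone moves $f$ by at most $2s\eta$. Each group element
is a product of at most $4^{s+1}$ of them, and the group average of $f$ is zero.
So $2s4^{s+1}\eta\ge1$, and $\|Y_if\|\le1-2^{-5s}$. If $R_i$ is the average over
permutations of the packet, it follows that
\[
\|Y_i\,(1+2^{-5s}(1-R_i))\|\le1 .
\]
For one class, the switches outside its cones can be moved to the end of the
product, and they commute with its $R_i$. So on vectors that are nontrivial in at
least $h$ packets of this class, $Q^s$ has norm at most $(1+2^{-5s})^{-h}$. An
irreducible of dimension greater than $L$ is nontrivial in at least
$(\log L)/m^2$ packets. Summing over the classes gives (a).

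\medskip
(b) Work on $\Omega_j\subset\Z_n^j$, put $\kappa=\theta/4$, and ignore factors
$2^{o(sj)}$. The {\it cell} of an input $x$ is $\lfloor(2^sx\bmod n)/2^s\rfloor$.
A cell has at most $2^s$ inputs, and an output can be reached from at most three
cells. So at a cost of $3^j$ we may fix the starting cell of every card. Then
$\|Q^s\|_4\le2^{o(sj)}$ by (\ref{f1}).

Call a card {\it sparse} if at most $2^{(1-\kappa)s}$ cards start within two cells
of it, and {\it dense} otherwise. Let $G$ be the group of permutations of the
labels of dense cards that preserve their cells. It commutes with our operator. On
the irreducibles of $G$ of dimension above $2^{\kappa sj}$, every singular value
has at least that multiplicity. So there the operator norm is at most
$2^{-\kappa sj/4}$, and we may restrict to the other irreducibles.

For each sparse card write $[1,s]=\emptyset+([1,s]-\emptyset)$, as in Section
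\ref{low}. In a term of the expansion, let $I$ be the set of cards that take the
second summand. Each of them must meet another card. With starts uniform in the
cells, a count of forests shows that this has probability at most
$2^{-\kappa s|I|/2}$. By (\ref{f1}), terms with $|I|\ge\kappa j$ have norm at most
$2^{-\kappa^2sj/8}$.

Each of the other sparse cards moves by $p^s=p^sE+p^s(1-E)$, where $E$ averages
over packets. Each row of $p^s(1-E)$ is supported on at most two packets, so
$\|p^s(1-E)\|\le2(m2^{-s})^{1/2}$. Hence terms in which $\kappa j$ or more cards
take this summand have norm at most $2^{-\kappa sj/4}$.

We claim that the remaining terms are annihilated by $1-P_{s,2^{\theta sj}}$. As
functions of the final positions, they depend on all but $2\kappa j$ sparse cards
only through their packets. Those $2\kappa j$ cards multiply the dimensions of
irreducibles of $R$ by at most $m^{2\kappa j}$. The dense cards end in a fixed
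union of packets with $O(2^{\kappa s}j)$ positions. So there are
$O(2^{\kappa s})^j$ ways to specify the final set of the dense cards from each
cell. The stabilizer in $R$ of such a specification acts through $G$, by
irreducibles of dimension at most $2^{\kappa sj}$. Thus every irreducible of $R$
that occurs has dimension at most $2^{4\kappa sj}$, as claimed.

\medskip
(c) Put $L=D^\theta$, $P=P_{s',L^{1/100}}$ and $r=\lfloor s/2s'\rfloor$. Apply to
the first $rs'$ steps the identity
\begin{equation}\label{expand}
Q^{rs'}=\sum_{i<r}\big(Q^{s'}(1-P)\big)^i\,Q^{s'}P\,Q^{(r-1-i)s'}+\big(Q^{s'}(1-P)\big)^r .
\end{equation}
It suffices to show that $\|PQ^u(1-P_{s,L})\|\le L^{-1/70}$ on $\cH$ for
$s/2\le u\le s$. Here $\cH$, $k$ and $\Theta$ belong to the scale $s'$, while
``packet'', $m$ and $R$ will refer to the scale $s$. We ignore factors
$\Theta^{O(1)}2^{O(k\log^2s)}$. By (\ref{theta}) they are at most $L^{1/1000}$ if
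$C(\theta)$ is large. By Lemma \ref{product} it is enough to prove that
\[
\|X(1-P_{s,L})\|\le L^{-1/36},\qquad\mbox{where }X=\la\phi|1_SQ^u1_{S'} .
\]
The stabilizer of the set $S'$ in $R$ has index at most $\binom nk$. It is a
product of two groups, one moving particles and one moving colors. So in a vector
from the range of $1_{S'}(1-P_{s,L})$, every component has dimension above
$L^{1/3}$ for one of the two groups. We bound $X$ on each kind of component.

{\it Particles.} At a cost of $3^k$, fix for each labelled particle the interval
$[i2^u,(i+1)2^u)$ in which it ends. Let $G$ be the group of permutations of labels
that preserve this assignment. It commutes with $X$. The allowed orderings of $S'$
form a regular representation of $G$, and packets lie inside these intervals. So
we need only consider irreducibles of $G$ of dimension above $L^{1/3}$.

The $(b,b')$ entry of $X^*X$ is an operator on colors. It is a sum, over pairs of
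systems with a common start and ends $b,b'$, of $ww'$ times a rank one
contraction. Split this sum according to whether $2^{\cyc}\le L^{2/9}$. Both parts
commute with $G$. By (\ref{route}), the entries of the first part have $2$-norm at
most $L^{2/9}2^{-uk}$. These norms sum to at most $2^{uk}$, so this part has
$2$-norm at most $L^{1/9}$. Its operator norm on our irreducibles is therefore at
most $L^{1/9-1/6}=L^{-1/18}$. By Lemma \ref{cycles}(b), the norms of the entries of
the second part have row and column sums at most $L^{-1/18}$. So $X$ has norm at
most $L^{-1/36}$ on these components.

{\it Colors.} By (\ref{hook}) it suffices to bound $X(\bigotimes_i\Pi_i)X^*$, where
$\Pi_i$ is a type for the $i$th packet and $\prod\Delta_i\ge L^{1/3}$. Let
\[
\tau_i=(1+m2^{-u})^{-1}\sum_{x\notin S}\ \max_{z\in\text{packet }i}p^u(x,z)\ |\phi_x\ra\la\phi_x| .
\]
By (\ref{reach}) its trace is at most $1$. Suppose that
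$\Tr(\tau_iZ_i\tau_iZ_i^*)\le1$ for all $i$. Consider the network $Q^u$ followed by
its reversal. If the card from $x\notin S$ passes through packet $i$ and ends at
$y$, put $F_x=|\la\phi_x,Z_i\phi_y\ra|$, with $\phi_y=0$ for $y\in S$. Then
$\sum_x[F_x]^2\le n(1+m2^{-u})^2$. The absolute row sums of
$X(\bigotimes Z_i^{\otimes})X^*$ are at most $\E\prod_xF_x$. By Lemma \ref{cs} and
AM--GM this is at most $\exp(k+nm2^{-u})\le\Theta^{O(1)}$. The same holds for the
column sums, and hence for the operator norm. Lemma \ref{extract} now bounds the
norm of $X(\bigotimes_i\Pi_i)X^*$ by $L^{-1/6}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{packet}]
Let $C$ be a constant that works in (c) for both $\theta$ and $\theta/100$, and put
$\theta_0=\theta/10^4$. We first find a scale $s_0\ge2C\xi$ with
$\Phi(s_0,D^{\theta_0})\le D^{-c}$.

If $2C\xi\le\lfloor(\log d)/20\rfloor$, take $s_0=\lfloor(\log d)/20\rfloor$. By
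(a) we may take $c=d^{-1/2}$.

Otherwise take $s_0=\lceil2C\xi\rceil$. Now $\xi$ is large, so (\ref{dim}) gives
$\log D\ge j(\xi-1)\ge s_0j/6C$. If $s_0j<\theta_0\log D$ then $\Phi=0$, because
irreducibles of $R$ on $\Omega_j$ have dimension at most $m^j$. If not, (b) gives
the bound with a constant $c>0$ that depends only on $\theta$.

Put $s_1=4s_0+\lceil\log^3d\rceil$ and $s_2=\lfloor\eps'd\rfloor$. We may assume
$c\le\theta_0/2$. Applying (c) to $(s_0,s_1)$ gives
$\Phi(s_1,D^{\theta/100})\le D^{-c}$. In both cases
$c\lfloor s_2/2s_1\rfloor\ge1$ if $\omega$ is small and $n$ is large. Applying (c)
to $(s_1,s_2)$ finishes the proof.
\end{proof}

\subsection{The gain from colors}
For the rest of the paper, $\Delta$, $\nu$, $k$ and $\cH_0$ refer to the scale
$s=\lfloor\eps d/4\rfloor$ unless we say otherwise.

\begin{lemma}\label{colorgain}
For every $\theta\in(0,1)$ there is an $\omega>0$ such that, for large $n$,
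\[
D\|Q^T(\lambda)\|_4^4=O\big(D^{9\theta}/\Delta+D^{-\theta/100}\big).
\]
\end{lemma}

\begin{proof}
We first show the following, for any scale $\lfloor\eps'd\rfloor$ with its own
$\Delta$, and with $P$ its projection at threshold $D^\theta$. If $\omega$ is small
and $d+\eps d/5\le u\le2d$, then
\begin{equation}\label{twosided}
D\,\|(PQ^uP)(\lambda)\|_4^4\le D^{9\theta}/\Delta .
\end{equation}
Let $\phi,\phi'$ be product states off $S,S'$. Let $\tau$ be the average of the
matrices $|\phi_x\ra\la\phi_x|$, and define $\tau'$ likewise. Suppose that
$\Tr(\tau Y\tau'Y^*)\le1$. If the card from $x\notin S$ ends at $y$, put
$F_x=|\la\phi_x,Y\phi'_y\ra|$, with $\phi'_y=0$ on $S'$. Let $Z$ be the conditional
mean of $\prod F_x$ given the paths of the particles. It is invariant under
rewiring. The matrix $\la\phi|1_SQ^uY^{\otimes(n-k)}1_{S'}|\phi'\ra$ is bounded
entrywise by the matrix $M$ of Lemma \ref{fourth}. By Lemma \ref{cs}, (\ref{one})
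and AM--GM, $z(a)\le(1+n2^{-u})^n=D^{o(1)}$. Since $kd=O(\log D)$, (\ref{f1}) gives
$\|M\|_4\le D^{o(1)}$. Lemma \ref{extract} now gives
\[
\|\la\phi|1_SQ^u\Pi1_{S'}|\phi'\ra\|_4\le D^{o(1)}\Delta^{-1/2}.
\]
Apply Lemma \ref{product} on both sides. Since $\Pi\cH$ contains $D_\nu$ copies of
$\lambda$, we get
$D_\nu\|(PQ^uP)(\lambda)\|_4^4\le D^{8\theta+o(1)}\Theta^{O(1)}\Delta^{-2}$.
With (\ref{split}) and (\ref{theta}) this proves (\ref{twosided}).

Next put $u_0=d+\lfloor\eps d/2\rfloor$, $\theta'=\theta/1000$,
$r=\lceil200/\theta'\rceil$ and $s'=\lfloor\eps d/8r\rfloor$. Let
$P=P_{s',D^{\theta'}}$. Expand the first $rs'$ steps of $Q^{u_0}$ by
(\ref{expand}), and the last $rs'$ steps by
\[
Q^{rs'}=\sum_{i<r}Q^{(r-i)s'}P\,\big(Q^{s'}(1-P)\big)^i+\big(Q^{s'}(1-P)\big)^r .
\]
By Lemma \ref{packet} the remainders contribute an operator of norm at most $3/D$.
Each of the other $r^2$ terms is bounded by (\ref{twosided}). Hence
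\begin{equation}\label{crit}
D\|Q^{u_0}(\lambda)\|_4^4\le D^{\theta/100}.
\end{equation}
Finally let $P=P_{s,D^\theta}$. We have $u_0+2s\le T$ and
\[
Q^{u_0+2s}=Q^s\,PQ^{u_0+s}P+Q^s(1-P)\,Q^{u_0+s}+Q^sPQ^{u_0}\,Q^s(1-P).
\]
Bound the first term by (\ref{twosided}), and the other two by Lemma \ref{packet}
and (\ref{crit}).
\end{proof}

\subsection{The gain from particles}\label{particles}
Put $N=n^k$.

\begin{lemma}\label{partgain}
For every $y\in(0,1)$ there are $c,\delta>0$ such that the following holds for
large $n$. If $k\ge n^{1-\delta}$ and $\Delta\le N^\delta$, then $Q^{d+s}$ acts on
$\cH_0$ as the sum of an operator of rank at most $N^y$ and an operator of
$4$-norm at most $N^{-c}$.
\end{lemma}

\begin{proof}
Put $K=\lceil8/y\rceil$, $m_A=2^s$ and $m_B=2^{d-s}$. We use a constant $\zeta$ that
is small in terms of $y$ and $\eps$, and we take $\delta$ much smaller than $\zeta$.
In Step 1, $\lesssim$ hides factors $N^{O(\delta)}$. Afterwards it hides factors
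$N^{O(\zeta)}$. The implied constants depend only on $y$ and $\eps$.

\medskip\noindent{\it Step 1: reduction to three subgroups.}
Write $Q^{d+s}=ABA'$, where $A=A'=Q^s$ and $B=Q^{d-s}$. We cut each factor $Q^u$
into independent pieces. Give the position $x$ at time $i$ the coordinate
$2^{u-i}x\in\Z_n$. The two inputs of a switch have the same coordinate, and along a
path the coordinate advances by less than $2^u$. Let
$\Lambda=\lceil n^{2\delta}\rceil$, and divide $\Z_n$ into arcs with lengths between
$\Lambda2^u$ and $2\Lambda2^u$. Fix the coins of the $O(nd/\Lambda)$ switches whose
coordinate is among the first $2^u$ points of an arc. No path can use free switches
from two arcs. So the network splits into independent pieces with fixed sets of
inputs and outputs, and the coordinates of a piece lie in an arc of length
$3\Lambda2^u$.

There are at most $m_B$ pieces of $A$, at most $m_B$ pieces of $A'$, and at most
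$m_A$ pieces of $B$. We call the pieces of $B$ {\it columns}. Multiplication by
$m_B$ maps $m_A$ consecutive points to points at mutual distance at least $m_B$,
and the same holds with $A$ and $B$ exchanged. Hence
\begin{equation}\label{transv}
\mbox{a piece of $A$ or $A'$ shares $O(\Lambda^2)$ positions with a column.}
\end{equation}

For each possible motion of the particles in a column, choose an assignment of them
to $K$ {\it parts}, such that at most a fraction $1/K$ of their collisions with each
other are within a part. Particles keep their parts throughout $ABA'$. Now specify
the fixed coins. At each of the four times $0,s,d,d+s$, specify also the color of
every colored position and the part of every particle position. This writes
$Q^{d+s}$ as a sum of $N^{O(\delta)}$ terms, and it suffices to treat one term, with
$N^{y/2}K^k$ in place of $N^y$.

Identify the four sets of particle positions, using bijections that respect parts
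and pieces. Let $\Gamma=\Gamma_1\times\dots\times\Gamma_K\subset S_k$ preserve the
parts. Let $H$, $C$ and $H'$ be the subgroups of $\Gamma$ that preserve the pieces
of $A$, $B$ and $A'$. Our term is a product $A_0B_0A_0'$ of contractions in
$\C[H]$, $\C[C]$ and $\C[H']$, acting on at most $K^k$ copies of the regular
representation of $\Gamma$. The three factors are bounded entrywise by the matrices
of $A,B,A'$ on $\Omega_k$. Also $B_0=\bigotimes_vB_v$ is a tensor product of
contractions over the columns $v$, because the signs from odd colors factor over
columns.

Norms now refer to the regular representation of $\Gamma$, unless a subgroup is
indicated. Write $|Y|$ for the $\ell^2$ norm of the coefficients of $Y$, so that
$\|Y\|_2^2=|\Gamma|\,|Y|^2$. The numbers and sizes of the pieces show that, up to
factors $N^{O(\delta)}$, we have $|H|=|H'|=m_A^k$, $|C|=m_B^k$ and $|\Gamma|=N$.
Apply (\ref{f1}) with $Z$ the indicator that all paths are always active, and divide
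by the index of the relevant subgroup in $S_k$. This gives
\begin{equation}\label{fours}
\|A_0\|_{4,H},\ \ \|B_0\|_{4,C},\ \ \|A_0'\|_{4,H'},\ \ \|A_0B_0\|_4,\ \ \|B_0A_0'\|_4\ \lesssim1 .
\end{equation}
Let $P\in\C[H]$ be the product over the parts of the central projections onto
irreducibles of $H\cap\Gamma_i$ of dimension at most $N^\zeta$. Define
$P'\in\C[H']$ likewise. By (\ref{fours}) and multiplicities,
$\|A_0(1-P)\|\lesssim N^{-\zeta/4}$, and similarly for $A_0'$. So, up to an error of
$4$-norm $\lesssim N^{-\zeta/4}$, our term is $A_0XA_0'$, where
\[
X=PB_0P' .
\]
It suffices to find $c_1>0$, depending only on $y$ and $\eps$, such that the
singular values of $X$ satisfy
\begin{equation}\label{sing}
s_R(X)\lesssim R^{-1/4}N^{-c_1/2}\qquad\mbox{for all }R\ge N^{y/2}.
\end{equation}

\medskip\noindent{\it Step 2: $X$ is small against products.}
The group $H$ has at most $2^k$ irreducibles, so the coefficients of $P$ are
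$\lesssim1/|H|$. Therefore, if $Y$ is supported on a subgroup $C'$ of $\Gamma$,
\begin{equation}\label{avg}
|PY|^2=\sum_{g\in H\cap C'}P(g)\la Y,gY\ra_{\ell^2}\lesssim\frac{|H\cap C'|}{|H|}\,|Y|^2 .
\end{equation}
By (\ref{transv}), $|H\cap C|\lesssim1$. So $\|PYP'\|_2\lesssim\|Y\|_{2,C}$ for
$Y\in\C[C]$. By duality, for any $Y$ the restriction of $PYP'$ to $C$ has $\ell^2$
norm $\lesssim|H|^{-1/2}|Y|$.

Call $F=F_1\otimes\dots\otimes F_K$, with $F_i\in\C[\Gamma_i]$, a {\it product}, and
write $\la X,F\ra=\Tr X^*F$. On the support of $B_0$ there are at most
$kd/2K+O(nd/\Lambda)$ collisions within parts. Apply Lemma \ref{cs} to the
restriction of the product $PFP'$ to $C$. Since $p^{d-s}\le1/m_B$, we get
\begin{equation}\label{inj}
|\la X,F\ra|\lesssim|\Gamma|\,N^{1/4K}\,m_B^{-k/2}\,|H|^{-1/2}|F|\lesssim N^{1/4K}\|F\|_2 .
\end{equation}

\medskip\noindent{\it Step 3: approximation by sums of products.}
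Let $\|Y\|_\wedge$ be the least value of $\sum\|F\|_2$ over all ways of writing $Y$
as a sum of products $F$. We claim that for each $\eta\in(0,1)$ there is a
$c(\eta)\in(0,\eta]$ with the following property. If $Y=\bigotimes_vY_v\in\C[C]$,
then $PYP'=Y_1+Y_2$, where
\begin{equation}\label{lowrank}
\|Y_1\|_\wedge\lesssim N^\eta\|Y\|_{2,C},\qquad\|Y_2\|_2\lesssim N^{-c(\eta)}\|Y\|_{2,C}.
\end{equation}

Normalize so that $|Y_v|=1$, and put $\kappa=\eta/4K$. Each $Y_v$ is a vector in a
tensor product of $K$ Hilbert spaces, one for each part. Let $\rho_{v,i}$ be the
partial trace of $|Y_v\ra\la Y_v|$ over all parts except $i$. Decompose the $i$th
space according to the eigenvalues of $\rho_{v,i}$, using dyadic ranges
$(b_{v,i}/2,b_{v,i}]$ and one last range below $1/N$. This splits $Y$ into
$O(kd)^{Km_A}\lesssim1$ terms, each a tensor product over columns. In each term the
partial traces have trace at most $1$ and norm at most $b_{v,i}$.

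Suppose that $\prod_vb_{v,i}>N^{-4\kappa}$ for every $i$. Then the term lies in a
tensor product of $K$ subspaces, each of dimension at most $2^{m_A}N^{4\kappa}$. So
does its image under $P$ and $P'$. Expanding in a product basis shows that this
image can be included in $Y_1$.

Now let $Y$ denote a term with $\prod_vb_{v,i}\le N^{-4\kappa}$ for some $i$. Let
$g,g'\in\Gamma_i$, and call $g$ {\it scattering} if it leaves at most $\kappa k$
points of part $i$ in their own column. We show that
\begin{equation}\label{mono}
|\la Y,gYg'\ra_{\ell^2}|\le N^{-2\kappa^2}\qquad\mbox{if $g$ is scattering.}
\end{equation}
Regard a function on $\Gamma_i$ as a tensor with one factor $\C^k$ for each point of
the part, recording the image of that point. The inner product is $\Tr(\rho U)$.
Here $\rho=\bigotimes_v\rho_{v,i}$, and $U$ permutes the factors according to $g$
and applies a unitary to each. Let $W$ be the set of points in some of the columns,
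and let $e$ be the number of points of $W$ that $g$ keeps in $W$. For a unit vector
$\psi$ on the other factors, $\la\psi|U|\psi\ra$ is the tensor product of a unitary
on $e$ factors and a product of two matrices of $2$-norm one. So its trace norm is
at most $n^e$, and
\[
|\Tr(\rho U)|\le n^e\prod_{v\subset W}b_{v,i}.
\]
Put each column in $W$ independently with probability $\kappa$. Then
$\E e\le2\kappa^2k$, and the logarithm of the right side has mean at most
$-2\kappa^2\log N$. This proves (\ref{mono}).

Collect the columns into groups of $m_*=\lfloor n^{\min(\kappa^2,\eps/10)}\rfloor$,
the last possibly smaller. Let $C_*\subset\Gamma_i$ preserve these groups, and put
$H_*=H\cap C_*$ and $H_*'=H'\cap C_*$. Let $P_*,P_*'$ project onto their
irreducibles of dimension at most $N^\zeta$, so that $P=PP_*$ and $P'=P_*'P'$.
Suppose that part $i$ has $k_i$ points. By (\ref{transv}), both $|H_*|$ and $|H_*'|$
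equal $m_*^{k_i}$ up to a factor $N^{O(\delta)}$, and a fraction
$\lesssim m_*^{-\kappa k}$ of $H_*$ is not scattering. Applying (\ref{avg}) with
$C'$ generated by $C$ and $C_*$, and then expanding $P_*$, gives
\[
|PYP'|^2\lesssim\frac{|H_*|}{|H|}\,|P_*YP_*'|^2
\lesssim\frac1{|H|}\sum_{g\in H_*}|\la YP_*',gYP_*'\ra_{\ell^2}| .
\]
Every summand is at most $|YP_*'|^2\lesssim1/|H_*'|$. For scattering $g$, expanding
$P'_*$ and using (\ref{mono}) shows that it is $\lesssim N^{-2\kappa^2}$. So the sum
is $\lesssim m_*^{-\kappa k}+N^{-\kappa^2}$. Since $|\Gamma|\lesssim|H||C|$, this
term can be included in $Y_2$, and (\ref{lowrank}) follows.

Next split each $B_v$ according to its singular values, again in dyadic ranges with
one last range below $1/N$. Let $1/N\le\sigma\le1$. Each resulting term of $B_0$
either has operator norm at most $\sigma$, or has all its nonzero singular values
above $2^{-m_A}\sigma$. In the second case its norm $\|\cdot\|_{2,C}$ is
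$\lesssim1/\sigma$, by (\ref{fours}). So $X=X_0+X_1+X_2$, where
\begin{equation}\label{threeparts}
\|X_0\|\lesssim\sigma,\qquad\|X_1\|_\wedge\lesssim N^\eta/\sigma,\qquad
\|X_2\|_2\lesssim N^{-c(\eta)}/\sigma .
\end{equation}

\medskip\noindent{\it Step 4: the singular values.}
We use (\ref{threeparts}) twice. First let $E$ be a product of orthogonal
projections, of rank $r\ge N^{y/4}$. Take $\eta=y/80$, $c_2=c(\eta)/2$ and
$\sigma=r^{-1/4}N^{-c_2}$. Multiplication by $E$ does not increase
$\|\cdot\|_\wedge$, so (\ref{inj}) gives
\[
\|EX\|_2^2=\la EX,E(X_0+X_2)\ra+\la X,EX_1\ra
\lesssim\|EX\|_2\,r^{1/4}N^{-c_2}+r^{1/4}N^{\eta+c_2+1/4K}.
\]
Since $\eta+3c_2+1/4K\le y/16$, it follows that
\begin{equation}\label{box}
\|EX\|_2\lesssim r^{1/4}N^{-c_2}.
\end{equation}

Second, take $\eta=c_2/4$, $c_1=c(\eta)$ and $\sigma=R^{-1/4}N^{-c_1/2}$. To prove
(\ref{sing}) we may assume that $s_R(X)\ge\sigma$. Let $U$ be obtained from $X$ by
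replacing its $R$ largest singular values by $1$ and the others by $0$. By
(\ref{threeparts}),
\begin{equation}\label{last}
R\,s_R(X)\le\la U,X\ra\lesssim R\sigma+\frac{N^\eta}{\sigma}\max_F|\la U,F\ra| ,
\end{equation}
where $F$ ranges over products with $\|F\|_2\le1$. Split each factor of $F$
dyadically by singular values. Values below $N^{-2}$ contribute negligibly. So we
may assume that $F$ has some rank $r$, and that $\|F\|\lesssim r^{-1/2}$. Let $E$ be
the projection onto its range. Then
\[
|\la U,F\ra|\lesssim\min\big(R\,r^{-1/2},\ \|EU\|_2\big),\qquad
\|EU\|_2\le\min\big(\sqrt r,\ \|EX\|_2/\sigma\big).
\]
If $r<N^{y/4}$, this is $\lesssim\sqrt R\,N^{-y/8}$. Otherwise (\ref{box}) bounds it
by
\[
(Rr^{-1/2})^{1/3}\,(r^{1/4}N^{-c_2}/\sigma)^{2/3}=\sqrt R\,N^{(c_1-2c_2)/3}.
\]
Both bounds are at most $\sqrt R\,N^{-c_1-\eta}=R\sigma^2N^{-\eta}$. So (\ref{last})
gives $s_R(X)\lesssim\sigma$, which is (\ref{sing}).
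\end{proof}

\begin{proof}[Proof of Lemma \ref{highlemma}]
At the scale $s$ we have $\ell/2e\ge n^{\eps/70}$. Take $c$ and $\delta$ from Lemma
\ref{partgain} with $y=\eps/100$, and decrease $\delta$ so that
$\delta\le\min(c,y)$. Take $\omega<\delta$ from Lemma \ref{colorgain} with
$\theta=\delta/20$. If $\Delta\ge D^{\delta/2}$, that lemma gives the result.

Suppose that $\Delta<D^{\delta/2}$. By (\ref{split}), $D\le\Delta N$. Hence
$D\le N^2$, $\Delta\le N^\delta$ and $k\ge n^{1-\delta}$, so Lemma \ref{partgain}
applies. By (\ref{split}) again, $D_\nu\ge N^{\eps/70}\ge2N^y$. Restrict $Q^{d+s}$
to $D_\nu$ copies of $\lambda$ in $\cH_0$. Each singular value then has multiplicity
at least $D_\nu$. So removing the largest $N^y$ of them leaves at least half of the
sum of their fourth powers. By the min-max principle,
$\frac12D_\nu\|Q^{d+s}(\lambda)\|_4^4\le N^{-4c}$. Since $d+s\le T$, we conclude that
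\[
D\|Q^T(\lambda)\|_4^4\le2\binom nk\Delta N^{-4c}\le2e^kN^{2\delta-4c}\le N^{-c}\le D^{-c/2}.
\qedhere
\]
\end{proof}

\end{document}
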